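\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Quad}{Quad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vC}{vC}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\ot}{\mathbin{\bar\otimes}}

\title[Counting the groups behind a property (T) factor]{Property (T) Factors Arising from Exactly $n$ Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\in\{1,2,3,\dots\}\cup\{\aleph_0\}$ we construct an ICC property~(T) group $\Gamma$ such that, up to isomorphism, exactly $n$ countable groups $\Lambda$ satisfy $L(\Lambda)\cong L(\Gamma)$. By a theorem of Popa, no other value is possible. The $n$ groups form $n$ commensurability classes. For $n\geq2$, the group $\Gamma$ has index three in a W$^*$-superrigid ICC property~(T) group.
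\end{abstract}

\maketitle

\section{Introduction}

Connes conjectured that an ICC group with property~(T) is determined by its von Neumann algebra \cite{Co82}. For a countable group $\Gamma$, put
$$
 \mathbf n(\Gamma)=\#\{\text{isomorphism classes of countable groups }\Lambda\text{ with }L(\Lambda)\cong L(\Gamma)\}.
$$
Thus $\Gamma$ is \textbf{W$^*$-superrigid} when $\mathbf n(\Gamma)=1$. For ICC property~(T) groups, Popa proved that $\mathbf n(\Gamma)\leq\aleph_0$ (\cite[Section~4]{Po07}; see also \cite[Proposition~3.5]{IPV}). Chifan--Ioana--Osin--Sun found the first such groups with $\mathbf n(\Gamma)=1$ \cite{CIOS}.

The conjecture was disproved in 2026. Zhou constructed an ICC property~(T) group with $\mathbf n(\Gamma)\geq2$ \cite{Zhou}. Independently, OpenAI constructed infinitely many mutually commensurable ones with the same factor, so the value $\aleph_0$ occurs \cite{OpenAI}. Both results come from exhibiting groups with a given factor. To obtain a finite value other than $1$, one must also exclude every further group, for a factor that is not superrigid. We do this and determine the whole range of $\mathbf n$.

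\begin{letterthm}\label{thm:main}
Let $n\in\{2,3,\dots\}\cup\{\aleph_0\}$. There is a countable group $\Gamma$ such that:
\begin{enumerate}
 \item $\Gamma$ is ICC and has property~(T);
 \item up to isomorphism, exactly $n$ countable groups $\Lambda$ satisfy $L(\Lambda)\cong L(\Gamma)$;
 \item these groups form exactly $n$ abstract commensurability classes;
 \item $\Gamma$ has index three in a W$^*$-superrigid ICC property~(T) group.
\end{enumerate}
In particular, the set of values of $\mathbf n$ on ICC property~(T) groups is $\{1,2,3,\dots\}\cup\{\aleph_0\}$.
\end{letterthm}

For $n=2$ this gives a pair as in the main theorem of \cite{Zhou}, and moreover no third group has the same factor. For every $n$, including $\aleph_0$, the groups in (2) are precisely the groups $\Gamma_b$ of \eqref{eq:groups}. Unlike the examples of \cite{Zhou}, they involve a group produced by small cancellation theory, so they are less explicit.

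\subsection*{Relation to earlier work}
The isomorphisms come from the mechanism of \cite{OpenAI,Zhou}: one probability measure preserving action may preserve several compact abelian group laws. Our laws are a version over $\F_4$ of the binary carry of \cite{OpenAI}, and for $n=\aleph_0$ we also borrow the idea of shifting the carry. The quadratic shear and the proof of property~(T) by counting zeros of polynomials are adapted from \cite{Zhou}.

The new part is the converse. Theorem~\ref{thm:rigidity} shows that, for a suitable acting group $H$, every group with the same factor arises from an invariant group law. Proposition~\ref{prop:laws} then finds all invariant laws. The group $H$ has a W$^*$-superrigid normal subgroup, obtained by combining a Rips construction with wreath-like products in the manner of \cite{CIOS,CIOSII}. We locate this subgroup inside an unknown group using Ozawa's solidity method \cite{BO} and Ioana's ultrapower technique \cite{DHI}. That argument is related to the rigidity results for groups with infinite center in \cite{CFT,DV}. The analogous counting problem for group measure space decompositions was studied by Krogager--Vaes \cite{KV}.

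\section{Construction of the groups}

Let $\F=\F_4$ and let $\zeta$ generate $\F^\times$. Let $R$ be the Leavitt algebra over $\F$, with generators $s_0,s_1,t_0,t_1$ and relations $t_is_j=\delta_{ij}$, $s_0t_0+s_1t_1=1$. It is simple \cite{Le}. It acts on the vector space $W_0$ with basis $e_0,e_1,\dots$ by
$$
 s_ie_m=e_{2m+i},\qquad t_ie_{2m+j}=\delta_{ij}e_m .
$$
Set $W=W_0^3$ and $Q_1=\EL_3(R)$.

\begin{lemma}\label{lem:Q1}
\begin{enumerate}
 \item $Q_1$ has property~(T), is recursively presented, and has no nontrivial finite quotient. It contains $z=\zeta\cdot\mathrm{id}_W$.
 \item If $1\neq g\in Q_1$, then $g-1$ has infinite rank on $W$.
 \item Every injective linear map from a finite-dimensional subspace of $W$ to $W$ extends to an element of $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\EL_3$ of a finitely generated unital ring has property~(T) \cite[Theorem~1.1]{EJ}. Since $R$ is finitely presented, the relations of $Q_1$ are recursively enumerable. Given a finite quotient, the $r\in R$ for which the elementary matrices $e_{ij}(r)$ die form a two-sided ideal of finite index, which must be $R$. Finally, $\zeta^3=1$ gives $z\in\SL_3(\F)=\EL_3(\F)$.

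(2) The elements of $R$ of finite rank form a proper ideal, which is zero.

(3) Let $F_m$ be the span of $e_0,\dots,e_{2^m-1}$. The elements $s_{i_1}\cdots s_{i_m}t_{j_m}\cdots t_{j_1}$ restrict to the matrix units of $\operatorname{End}(F_m)$. So the stabilizer of $F_m^3$ in $Q_1$ induces all of $\EL_3(\operatorname{End}F_m)=\SL(F_m^3)$. Take $m$ large.
\end{proof}

Fix $n$ as in Theorem~\ref{thm:main}. We choose a group $Q_2$ acting on compact $\F$-vector spaces $U$ and $U'$.
\begin{itemize}
 \item If $n$ is finite, let $Q_2=\{1\}$ and $U=U'=\F^{n-1}$.
 \item If $n=\aleph_0$, let $Q_2=\SL_3(\F_2[t])$. Let $U$ and $U'$ be the spaces of linear and of quadratic forms on the $\F$-vector space $\F[t]^3$.
\end{itemize}
In the second case $U\cong\widehat A^{\,2}$ and $U'\cong\widehat C^{\,2}$ in the notation of \cite{Zhou}. By \cite[Propositions~4.1 and~4.4, Lemma~5.2]{Zhou}, $Q_2$ has property~(T), every nontrivial character of $U'$ has infinite $Q_2$-orbit, and there is an open subgroup $O$ of $V=U\times U'$ with
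\begin{equation}\label{eq:detector}
 \nu(V\setminus\{0\})\leq48\,\nu(V\setminus O)
\end{equation}
for all $Q_2$-invariant probability measures $\nu$ on $V$. For finite $n$, \eqref{eq:detector} holds with $O=\{0\}$.

A map $y:W\to U'$ is \textbf{quadratic} if $y(\lambda w)=\lambda^2y(w)$ and $y(w+w')-y(w)-y(w')$ is $\F$-bilinear. Let
$$
 X=\Lin(W,U)\times\Quad(W,U'),
$$
with the topology of pointwise convergence and the product $\mu$ of the Haar measures. We regard $\xi=(x,y)\in X$ as a map $W\to V$. Put
$$
 Q=Q_1\times Q_2,\qquad Q^+=Q\times\F^\times .
$$
The group $Q^+$ acts on $X$. Here $Q_1$ acts through $W$, $Q_2$ acts through $V$, and the last factor acts trivially on $U$ and by scalars on $U'$.

\begin{lemma}\label{lem:free}
The action of $Q^+$ on $(X,\mu)$ is essentially free.
\end{lemma}

\begin{proof}
Let $q=(g,g',\lambda)\neq1$. Its fixed set is a closed subgroup of the product group $X$, so it suffices to show that $q-1$ has infinite image. If $g'\neq1$, then $g'$ is not a scalar, and we can choose $u\in U$ with $u,g'u$ independent. Then $q-1$ is injective on $\Lin(W,\F u)$. If $g'=1$ and $g\ne1$, apply Lemma~\ref{lem:Q1}(2) to $\Lin(W,U)$. If $g'=1$ and $g=1$, then $q-1$ is injective on $\Quad(W,U')$.
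\end{proof}

Let $\cB$ be the set of continuous symmetric $Q_2$-equivariant $\F$-bilinear maps $b:U\times U\to U'$. For $b\in\cB$ define
\begin{equation}\label{eq:law}
 (x,y)+_b(x',y')=\bigl(x+x',\ y+y'+b(x,x')\bigr),
\end{equation}
where $b(x,x')(w)=b(x(w),x'(w))$. This makes $X$ a compact abelian group $X_b$, on which $Q$ acts by automorphisms. For $b=0$, so does $Q^+$. Let $D_b$ be the Pontryagin dual of $X_b$. The element $z$ acts by scalars different from $1$ on the subgroup $\Quad(W,U')$ and on the quotient $\Lin(W,U)$. Hence
\begin{equation}\label{eq:z}
 z-1\text{ is an automorphism of }D_b .
\end{equation}

It remains to choose the acting group. We refer to \cite[Chapter~15]{BO} for bi-exactness.

\begin{proposition}\label{prop:H}
There is an extension $1\to K\to H^+\to Q^+\to1$ such that:
\begin{itemize}
 \item[(H1)] $K$ is infinite, perfect and has property~(T), and every nontrivial element of $H^+$ has infinitely many $K$-conjugates;
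 \item[(H2)] $H^+$ is bi-exact;
 \item[(H3)] if $G$ is a countable group and $\theta:L(K)^t\to L(G)$ is an isomorphism, then $t=1$ and $\theta$ is unitarily conjugate to the map induced by a group isomorphism $K\to G$.
\end{itemize}
\end{proposition}

\begin{proof}
By Higman's theorem \cite{Hi}, $Q^+$ embeds in a finitely presented group $Q^\sharp$. Any two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind \cite{Ol}. Hence there is one that is perfect and has property~(T). Applying \cite[Corollary~1.2]{BeOs} to it gives an extension $1\to G_0\to G_1\to Q^\sharp\to1$, where $G_1$ is torsion-free hyperbolic and $G_0$ is perfect with property~(T). Since $Q^\sharp$ has torsion, $G_0\neq\{1\}$.

Let $J$ be the normal closure in $G_1$ of a large power of a nontrivial element of $G_0$. By \cite[Theorem~1.4]{CIOS}, $G_1/J$ is hyperbolic and ICC, and $G_1/[J,J]$ is a wreath-like product. More precisely, $J/[J,J]=\bigoplus_I\Z$, and $G_1/J$ permutes the summands transitively with finite stabilizers. Let $K=G_0/[J,J]$, and let $H^+$ be the preimage of $Q^+$ in $G_1/[J,J]$.

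Since $K$ is perfect and nontrivial, $G_0/J$ is a nontrivial normal subgroup of $G_1/J$. Its finite index subgroups therefore have full limit set, and hence trivial centralizer in $G_1/J$. So $G_0/J$ is ICC, and an element of $H^+$ with finitely many $K$-conjugates lies in $\bigoplus_I\Z$. Such an element is trivial because all $K$-orbits in $I$ are infinite. This proves (H1).

A wreath-like product with amenable base, bi-exact quotient and finite stabilizers is bi-exact \cite[Theorem~A]{CY}, and bi-exactness passes to subgroups. This gives (H2).

Finally, $K$ is a property~(T) wreath-like product with nontrivial abelian base and finite stabilizers, over a nontrivial ICC subgroup of a hyperbolic group. For such groups, \cite[Theorem~1.3]{CIOS} gives (H3) up to a character of $K$, and $K$ has no nontrivial character.
\end{proof}

Let $H<H^+$ be the preimage of $Q$. The pair $K\lhd H$ also satisfies (H1)--(H3). Let $H$ and $H^+$ act through $Q$ and $Q^+$, and define
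\begin{equation}\label{eq:groups}
 \boxed{\quad\Gamma_b=D_b\rtimes H\quad(b\in\cB),\qquad \Gamma^+=D_0\rtimes H^+.\quad}
\end{equation}

\section{Isomorphism of the group von Neumann algebras}

\begin{proposition}\label{prop:iso}
For every $b\in\cB$ we have $L(\Gamma_b)\cong L(\Gamma_0)$.
\end{proposition}

\begin{proof}
By Fubini's theorem, the translations \eqref{eq:law} preserve $\mu$. So $\mu$ is the Haar measure of $X_b$. The Fourier transform identifies $L(\Gamma_b)$ with $L^\infty(X,\mu)\rtimes H$, which does not depend on $b$.
\end{proof}

\section{Property (T) and the ICC property}

\begin{proposition}\label{prop:T}
The groups $\Gamma_b$ and $\Gamma^+$ are ICC and have property~(T).
\end{proposition}

\begin{proof}
By (H1), an element with finite conjugacy class lies in the abelian kernel. It is fixed by $Q_1$, which has no nontrivial finite quotient. By \eqref{eq:z} it is trivial.

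Let $\nu$ be a $Q$-invariant probability measure on $X$, and fix $0\ne w_0\in W$. Let $F\subset W$ be a finite-dimensional subspace. A nonzero polynomial of degree at most two over $\F_4$ vanishes on at most half of $F$. Since $Q_1$ is transitive on $W\setminus\{0\}$,
$$
 \tfrac12\,\nu\{\xi|_F\neq0\}\leq\frac1{|F|}\sum_{w\in F}\nu\{\xi(w)\neq0\}\leq\nu\{\xi(w_0)\ne0\}.
$$
The law of $\xi(w_0)$ is $Q_2$-invariant. Letting $F$ increase and using \eqref{eq:detector}, we get
\begin{equation}\label{eq:T}
 \nu(X\setminus\{0\})\leq96\,\nu\{\xi(w_0)\notin O\}.
\end{equation}

Now let a unitary representation of $\Gamma_0$ have almost invariant unit vectors $\eta_i$. The group $H$ has property~(T) because $K$ and $Q$ do, so we may take the $\eta_i$ to be $H$-fixed. Their spectral measures $\nu_i$ on $X_0=\widehat{D_0}$ are $Q$-invariant and converge weakly to the point mass at $0$. By \eqref{eq:T}, $\nu_i(\{0\})\to1$. So the projection of $\eta_i$ onto the $D_0$-fixed vectors is eventually nonzero, and it is $\Gamma_0$-fixed. Thus $\Gamma_0$ has property~(T), and so does its finite extension $\Gamma^+$. For ICC groups, property~(T) depends only on the factor \cite{CJ}, which handles $\Gamma_b$.
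\end{proof}

\section{Distinguishing the groups}

For $b\in\cB$, the map $u\mapsto b(u,u)$ is additive and Frobenius-semilinear. Denote its kernel by $U_b$.

\begin{proposition}\label{prop:count}
If $n$ is finite, the groups $\Gamma_b$ form exactly $n$ isomorphism classes and exactly $n$ commensurability classes. If $n=\aleph_0$, they form infinitely many commensurability classes.
\end{proposition}

\begin{proof}
Let $\Gamma^0<\Gamma_b$ have finite index. On a finite quotient of the $Q$-module $D_b$, the map $z-1$ is both zero and surjective. So there is no nonzero such quotient, and the normal core of $\Gamma^0$ contains $D_b$. Thus $\Gamma^0=D_b\rtimes H^0$, where $H^0$ has finite index in $H$ and is ICC. In a bi-exact group, infinite subgroups have amenable centralizers. Hence $D_b$ is the largest normal subgroup of $\Gamma^0$ with nonamenable centralizer.

By Lemma~\ref{lem:free}, the group of automorphisms that $\Gamma^0$ induces on $D_b$ is $Q_1\times Q_2^0$, with $Q_2^0$ of finite index in $Q_2$. As $Q_2$ is residually finite, $Q_1$ is the intersection of its finite index subgroups. The centralizer of $Q_1$ in it is $\langle z\rangle\times Q_2^0$, by Lemma~\ref{lem:Q1}(3). The lengths of the following two $\Z Q_1$-modules are therefore commensurability invariants of $\Gamma_b$:
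$$
 2D_b,\qquad \{d\in D_b/2D_b: Q_2\cdot d\text{ is finite}\}.
$$
In $X_b$ we have $2(x,y)=(0,b(x,x))$. So $2D_b$ is dual to $\Lin(W,U/U_b)$, and $D_b/2D_b$ is dual to the subgroup $\Lin(W,U_b)\times\Quad(W,U')$ of $X_b$. The dual of $\Lin(W,\F)$ is $W$, which is a simple $\Z Q_1$-module.

Let $n$ be finite. The first invariant is $\dim U/U_b$, and it takes each of the values $0,\dots,n-1$. Suppose it is the same for $b$ and $b'$. After linear changes of coordinates in $U$ and $U'$, we have $b(u,u)=b'(u,u)$ for all $u$. Then $b-b'$ is alternating, so it is the polarization of a quadratic map $c:U\to U'$. The shear $(x,y)\mapsto(x,y+c\circ x)$ is a $Q$-equivariant isomorphism $X_b\to X_{b'}$. Hence $\Gamma_b\cong\Gamma_{b'}$.

Let $n=\aleph_0$. For $j\geq0$, let $b_j(u,v)$ be the quadratic form $e\mapsto u(t^je)v(t^je)$. Then $\dim U_{b_j}=3j$ and $b_j$ vanishes on $U_{b_j}\times U_{b_j}$. So $D_{b_j}/2D_{b_j}$ is the direct sum of $W^{3j}$ and the dual of $\Quad(W,U')$. All $Q_2$-orbits in the first summand are finite. As a $Q_2$-module, the second is a sum of copies of $\widehat{U'}$, so its nonzero orbits are infinite. The second invariant is thus $3j$.
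\end{proof}

\section{The invariant group laws}

In the next lemma, $U$ and $U'$ may be any finite or countable products of copies of $\F$. In particular, it applies to $X\times X$ in place of $X$.

\begin{lemma}\label{lem:equivariant}
Every measurable $Q_1$-equivariant map $\Phi:X\to\Quad(W,\F)$ is almost everywhere of the form $\Phi(x,y)=c\circ x+\ell\circ y$, with $c$ a continuous quadratic form on $U$ and $\ell$ a continuous linear form on $U'$. Every measurable $Q_1$-equivariant map $X\to\Lin(W,\F)$ is almost everywhere of the form $(x,y)\mapsto a\circ x$, with $a$ continuous and linear.
\end{lemma}

\begin{proof}
Fix $w\neq0$ and let $Q_w<Q_1$ be its stabilizer. Let $\chi$ be a character of $X_0$ with finite $Q_w$-orbit. Choose a finite-dimensional $F\ni w$ such that all characters in this orbit depend only on $\xi|_F$. Choose $g\in Q_w$ with $gF\cap F=\F w$. Then $\chi$ also depends only on $\xi|_{gF}$. Let $p:W\to F$ be a projection with $p(gF)=\F w$. If $\xi(w)=0$, then $\xi\circ p$ agrees with $\xi$ on $F$ and vanishes on $gF$, so $\chi(\xi)=1$. Thus $\chi$ depends only on $\xi(w)$. By Fourier expansion, so does every $Q_w$-invariant function. By transitivity, there is a single measurable $f:V\to\F$ with
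$$
 \Phi(\xi)(w)=f(\xi(w))\qquad\text{for all }w\neq0\text{ and almost every }\xi .
$$

Take independent $w_0,\dots,w_3\in W$ and put $w_\epsilon=w_0+\sum_i\epsilon_iw_i$ for $\epsilon\in\{0,1\}^3$. The values of a quadratic form at these eight points sum to zero. For random $(x,y)$, we have $u_\epsilon:=x(w_\epsilon)=u_0+\sum_i\epsilon_ih_i$ with $u_0,h_1,h_2,h_3$ independent and Haar distributed. The tuple $(y(w_\epsilon))_\epsilon$ is independent of them, and is Haar distributed on the tuples with sum zero.

Let $\psi:\F\to\{\pm1\}$ be an additive character, and expand $\psi(f(u,u'))=\sum_{\chi\in\widehat{U'}}f_\chi(u)\chi(u')$. Here $|f_\chi|\leq1$, and four of the $u_\epsilon$ are independent. Therefore
$$
 1=\sum_\chi\mathbb E\prod_\epsilon f_\chi(u_\epsilon)\leq\sum_\chi\|f_\chi\|_1^4\leq\sum_\chi\|f_\chi\|_2^4,\qquad\text{while}\quad\sum_\chi\|f_\chi\|_2^2=1 .
$$
So exactly one $f_\chi$ is nonzero. Call it $\phi$; it takes values $\pm1$. Put $\phi_h(u)=\phi(u+h)\phi(u)$. The first equality above reads $\mathbb E_h\|\widehat{\phi_h}\|_4^4=1$. Hence, for almost every $h$, the function $\phi_h$ is a character up to sign. Such functions form a closed discrete subset of $L^2(U)$, and $h\mapsto\phi_h$ is continuous. It follows that $\phi_h=1$ for all $h$ in an open subgroup. So $\phi$ agrees almost everywhere with a continuous function.

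Varying $\psi$, we may assume that $f(u,u')=c(u)+\ell(u')$, with $c$ continuous and $\ell$ continuous and additive. By continuity, $f\circ\xi$ agrees on $W\setminus\{0\}$ with a quadratic form for \emph{every} $\xi$. Taking $\xi=0$ gives $c(0)=0$. Taking $y=0$ shows that $c$ is quadratic, and taking $x=0$ shows that $\ell$ is $\F$-linear.

For a map to $\Lin(W,\F)$, apply the result to its pointwise square. All the forms $c\circ x+\ell\circ y$ are then additive. So $\ell=0$ and $c$ is the square of a linear form.
\end{proof}

\begin{proposition}\label{prop:laws}
Let $\Sigma$ be a $Q$-invariant group of unitaries in $L^\infty(X,\mu)$ that is an orthonormal basis of $L^2(X,\mu)$. Then $\Sigma=D_b$ for some $b\in\cB$. If $\Sigma$ is $Q^+$-invariant, then $b=0$.
\end{proposition}

\begin{proof}
We have $L^\infty(X)=L^\infty(\widehat\Sigma)$ equivariantly. So the group law of $\widehat\Sigma$ becomes a measure preserving $Q$-equivariant map $m:X\times X\to X$. By Lemma~\ref{lem:equivariant}, applied coordinatewise, we may take $m$ to be continuous. It is then commutative, associative and equivariant everywhere, and
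$$
 m\bigl((x,y),(x',y')\bigr)=\bigl(a(x+x'),\ \ell(y+y')+c(x,x')\bigr).
$$
Here $a:U\to U$ and $\ell:U'\to U'$ are linear, $c:U^2\to U'$ is quadratic and symmetric, and all three are applied pointwise.

Associativity gives $a^2=a$ and $\ell^2=\ell$. Since $m$ is surjective, so is $a$. For almost every $\xi$, the map $m(\xi,\cdot)$ is injective off a null set, so $\ell$ is injective. Thus $a$ and $\ell$ are identity maps. Write $c(u,v)=c_0(u)+c_0(v)+b(u,v)$ with $b$ symmetric and bilinear. Associativity now reads
$$
 c(u,v)+c(u+v,v')=c(v,v')+c(u,v+v'),
$$
and $v=v'=0$ gives $c_0=0$. So $m$ is the law $+_b$, and equivariance gives $b\in\cB$. Every element of $\Sigma$ is a character for $m$, so $\Sigma\subset D_b$. Both are orthonormal bases, so they are equal. In the $Q^+$-invariant case, equivariance also gives $\zeta b=b$.
\end{proof}

\section{There are no other groups}

\begin{theorem}\label{thm:rigidity}
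Let $1\to K\to H\to Q\to1$ be any extension of countable groups satisfying \textup{(H1)--(H3)}. Let $Q$ act on a countable abelian group $D$. Assume that $\Gamma=D\rtimes H$ is ICC and that $Q$ acts essentially freely on $\widehat D$. If $L(\Lambda)\cong L(\Gamma)$, then there are
\begin{itemize}
 \item a $Q$-invariant group $\Sigma$ of unitaries in $L^\infty(\widehat D)$ that is an orthonormal basis of $L^2(\widehat D)$, and
 \item an extension $1\to\Sigma\to E\to Q\to1$ inducing this action on $\Sigma$,
\end{itemize}
such that $\Lambda$ is isomorphic to the fiber product $E\times_QH$.
\end{theorem}

Throughout this section $M=L(\Gamma)=L(\Lambda)$, with canonical unitaries $(u_\gamma)_{\gamma\in\Gamma}$ and $(v_g)_{g\in\Lambda}$. The group $\Lambda$ is ICC. Put
$$
 A=L(D),\qquad N=L(K),\qquad P=L(D\times K)=A\ot N .
$$
These subalgebras are regular. By (H1), $N'\cap M=A$. By essential freeness, $A'\cap M=P$.

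\subsection*{Intertwining}
For unital von Neumann subalgebras $B_1,B_2\subset M$, let
$$
 I(B_1,B_2)=\Bigl\{x\in M:\ (B_1)_1\,x\subset\textstyle\sum_ix_i\,(B_2)_1\text{ for finitely many }x_i\in M\Bigr\},
$$
where $(\cdot)_1$ is the unit ball. This is a linear space. Popa's relation $B_1\prec B_2$ holds if and only if $I(B_1,B_2)\neq0$. It fails if and only if some (equivalently, any) group of unitaries generating $B_1$ contains a sequence $w_j$ with $\|E_{B_2}(xw_jy)\|_2\to0$ for all $x,y\in M$ \cite[Section~2]{Po06}. We write $B_1\prec^fB_2$, and call the intertwining \textbf{full}, if $I(B_1,B_2)$ is dense in $L^2(M)$. The following facts are standard.

\begin{lemma}\label{lem:I}
\begin{enumerate}
 \item $I(B_1,B_2)I(B_2,B_3)\subset I(B_1,B_3)$. So if $B_1\prec B_2\prec B_3$ and one of the two is full, then $B_1\prec B_3$.
 \item If $B_1\prec B_2$, then $B_2'\cap M\prec B_1'\cap M$.
 \item If $B_1$ and $B_2$ commute, $B_1\prec B$ and $B_2\prec^fB$, then $B_1\vee B_2\prec B$.
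 \item Let $S,T<\Lambda$ and $\Omega=\{g:SgT/T\text{ is finite}\}$. Then $\{v_g:g\in\Omega\}\subset I(L(S),L(T))\subset\ell^2(\Omega)$.
 \item Let $G$ be a property~(T) subgroup of $\Gamma$ or $\Lambda$, with $L(G)\prec B$. If $B$ is generated by increasing subalgebras $B_j$, then $L(G)\prec B_j$ for some $j$. If $B=L(S)$ and $T\lhd S$ with $S/T$ amenable, then $L(G)\prec L(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate, and (2) is \cite[Lemma~3.5]{Va}.

(3) Suppose that products $w_jw_j'$ of unitaries $w_j\in B_1$ and $w'_j\in B_2$ witness $B_1\vee B_2\not\prec B$. For $y\in I(B_2,B)$ we have $w_jy\in\sum_iw_jw'_jy_i(B)_1$, so $\|E_B(xw_jy)\|_2\to0$. By density this holds for all $y$, contradicting $B_1\prec B$.

(4) The first inclusion follows by decomposing $S$ into cosets of $S\cap gTg^{-1}$. Let $x\in I(L(S),L(T))$ have Fourier coefficient $\lambda\neq0$ at $g$. For $s\in S$, projecting $v_sx$ onto $\ell^2(sgT)$ gives $|\lambda|\leq\sum_i\|1_{sgT}\,x_i\|_2$. Only finitely many cosets $sgT$ can satisfy this.

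(5) Choose a homomorphism $\varphi:L(G)\to M_r(B)$ and a nonzero row $v$ over $M$ with $av=v\varphi(a)$. By property~(T), trace preserving u.c.p.\ maps on $B$ that tend to the identity do so uniformly on the entries of $\varphi(G)$. Apply this to the expectations onto $B_j$, or to the multipliers given by finitely supported positive definite functions on $S/T$. Let $x\ne0$ be an entry of $v$. In each case, all of $Gx$ lies within $\|x\|_2/2$ of a finite sum $\sum_ix_i(B_0)_1$, with $B_0=B_j$ or $B_0=L(T)$. Then $\sum_i\|E_{B_0}(x_i^*wx)\|_2\geq\|x\|_2^2/2$ for all $w\in G$.
\end{proof}

\begin{lemma}\label{lem:comm}
Let $B\subset M$ be regular and let $S<\Lambda$ satisfy $B\prec L(S)\prec B$. Then both intertwinings are full, and $S$ is commensurated by $\Lambda$.
\end{lemma}

\begin{proof}
By regularity, the closures of $I(L(S),B)$ and $I(B,L(S))$ are $pL^2(M)$ and $L^2(M)p'$ for nonzero projections $p,p'\in M$. Let $\Omega=\{g:SgS/S\text{ is finite}\}$. Lemma~\ref{lem:I}(1),(4) gives $pMp'\subset\ell^2(\Omega)$. Since $M$ is a factor, $pMp\subset L(\langle\Omega\rangle)$. So $M\prec L(\langle\Omega\rangle)$, and $\langle\Omega\rangle$ has finite index in $\Lambda$.

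For $g\in\Omega$ we have $v_gI(L(S),B)\subset I(L(S),B)$. Thus $v_gpv_g^*\leq p$, with equality because the traces agree. Since $\Lambda$ is ICC, $p=1$. Likewise $p'=1$, and then $\Omega=\Lambda$.
\end{proof}

\subsection*{Solidity and the ultrapower technique}
Since $D$ is amenable and $H$ is bi-exact, $\Gamma$ is bi-exact relative to $D$, and $\Gamma\times\Gamma$ is bi-exact relative to $\{\Gamma\times D,D\times\Gamma\}$ \cite[Sections~15.2 and~15.3]{BO}. We use the following three results.
\begin{itemize}
 \item[(F1)] If $B\subset M\ot M$ has nonamenable relative commutant, then $B\prec M\ot A$ or $B\prec A\ot M$ \cite[Theorem~15.1.5]{BO}.
 \item[(F2)] There is a u.c.p.\ map $\Psi:C^*_\lambda(\Gamma)\otimes_{\min}C^*_\rho(\Gamma)\to\mathbb B(\ell^2\Gamma)$ such that each $\Psi(a\otimes a')-aa'$ lies in the hereditary C$^*$-algebra generated by the projections onto the spaces $\ell^2(\gamma D)$ \cite[Lemma~15.1.4]{BO}.
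 \item[(F3)] Let $\Delta(v_g)=v_g\otimes v_g$. If $\Delta(B_1)\prec M\ot B_2$, there are decreasing subgroups $S_j<\Lambda$ with $B_1\prec L(S_j)$ for all $j$ and $B_2'\cap M\prec L(\bigcup_jC_\Lambda(S_j))$ \cite[Theorem~4.1]{DHI}.
\end{itemize}

Call an abelian subgroup $S<\Lambda$ \textbf{good} if $A\prec L(S)$ and $N\prec L(C)$, where $C=C_\Lambda(S)$. For good $S$, Lemma~\ref{lem:I}(2) gives $L(S)\prec A$ and $L(C)\prec P$. Lemma~\ref{lem:comm} gives $A\prec^fL(S)$, and then Lemma~\ref{lem:I}(3) gives $P\prec L(C)$. By Lemma~\ref{lem:comm} again, $S$ and $C$ are commensurated and
\begin{equation}\label{eq:good}
 A\prec^fL(S)\prec^fA,\qquad P\prec^fL(C)\prec^fP .
\end{equation}
For $T<\Lambda$, let $\vC(T)$ be the group of elements of $\Lambda$ with finitely many $T$-conjugates. The next lemma is Ozawa's solidity argument, run with operator coefficients.

\begin{lemma}\label{lem:vC}
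If $S$ is good and $T<C_\Lambda(S)$ is nonamenable, then $[\vC(T):S]<\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then $T$ acts by conjugation on $\vC(T)/S$ with infinitely many orbits. So there are finite $T$-conjugacy classes $O_j\subset\Lambda$ with pairwise disjoint images in $\Lambda/S$. Put
$$
 \xi_j=|O_j|^{-1/2}\sum_{g\in O_j}v_g\otimes\delta_g\in L^2(M)\otimes\ell^2(\Lambda).
$$
Fix $\gamma\in\Gamma$. Since $A\prec^fL(S)$, the set $u_\gamma(A)_1$ is supported on finitely many cosets $gS$, up to an arbitrarily small uniform error in $\|\cdot\|_2$. Hence
\begin{equation}\label{eq:escape}
 \max_{g\in O_j}\|E_A(u_\gamma^*v_g)\|_2\to0 .
\end{equation}

Let $\omega$ be a limit point of the vector states of the $\xi_j$ on the algebraic tensor product $M\odot M'\odot\mathbb B(\ell^2\Lambda)$. It restricts to the traces of $M$ and $M'$, so its GNS representation is normal on both. By (F2) and \eqref{eq:escape}, $\omega$ is continuous for the minimal norm on $C^*_\lambda(\Gamma)\odot C^*_\rho(\Gamma)\odot\mathbb B(\ell^2\Lambda)$. So is the GNS representation, since its cyclic vector is cyclic for this subalgebra.

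The first two C$^*$-algebras are exact, hence locally reflexive. For a locally reflexive $\mathcal A$ and any $\mathcal C$, the map $\mathcal A^{**}\odot\mathcal C\to(\mathcal A\otimes_{\min}\mathcal C)^{**}$ is continuous for the minimal norm \cite[Chapter~9]{BO}. Applying this twice, we see that $\omega$ extends to $M\otimes_{\min}M'\otimes_{\min}\mathbb B(\ell^2\Lambda)$.

Let $\alpha$ be the conjugation representation of $T$ on $\ell^2\Lambda$, and let $J$ be the canonical conjugation of $L^2(M)$. By Fell absorption, $t\mapsto v_t\otimes Jv_tJ\otimes\alpha_t$ is a multiple of the regular representation of $T$. But $\omega$ equals $1$ on all these unitaries. So $T$ is amenable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
\emph{Step 1: there is a good normal subgroup $S$ that is the center of $C=C_\Lambda(S)$.}

The algebra $\Delta(A)$ commutes with the nonamenable algebra $\Delta(N)$. By (F1) and the symmetry of $\Delta$, we get $\Delta(A)\prec M\ot A$. By (F3) and Lemma~\ref{lem:I}(5), there is $S_0<\Lambda$ with $A\prec L(S_0)$ and $N\prec L(C_\Lambda(S_0))$. Then $L(S_0)\prec A$ by Lemma~\ref{lem:I}(2). By Lemma~\ref{lem:comm}, $S_0$ is commensurated and $L(S_0)\prec^fA$. So $L(S_0)$ is of type~I, and $S_0$ is virtually abelian \cite{Ka}. Any abelian finite index subgroup $S_1<S_0$ is good.

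The group $C_1=C_\Lambda(S_1)$ is nonamenable and commensurated. So $S_2=\vC(C_1)$ is normal in $\Lambda$, and $[S_2:S_1]<\infty$ by Lemma~\ref{lem:vC}. Hence $C_\Lambda(S_2)$ has finite index in $C_1$, and the center $S_3$ of $S_2$ contains a finite index subgroup of $S_1$. Thus $S_3$ is good and normal. Let $S$ be the center of $C=C_\Lambda(S_3)$. It contains $S_3$ and has centralizer $C$, as required.

\smallskip
\emph{Step 2: $L(S)'\cap M=L(C)$.}

It suffices to show that the faithful action of $\Lambda/C$ on $\widehat S$ is essentially free. By Lemma~\ref{lem:I}(2) and \eqref{eq:good}, $L(S)'\cap M\prec L(C)$. Suppose that almost all stabilizers are infinite, and enumerate $\Lambda/C$. For each $j$, choose projections $p_{j,g}\in L^\infty(\widehat S)$ with sum $1$, where $g$ runs through representatives of the cosets after the $j$th and fixes the support of $p_{j,g}$ pointwise. The unitaries $\sum_gp_{j,g}v_g$ witness $L(S)'\cap M\not\prec L(C)$, a contradiction.

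So some finite $F<\Lambda/C$ is such that the set $Y$ of points with stabilizer $F$ has positive measure. Translates of $Y$ are equal or disjoint, so $1_Y$ has finitely many $\Lambda$-conjugates. Since $\Lambda$ is ICC, $Y$ is conull. By faithfulness, $F$ is trivial.

\smallskip
\emph{Step 3: $G=C/S$ has property~(T).}

Since $N\prec L(C)$, there is a homomorphism $\varphi:pNp\to qL(C)q$ with $N\prec N_1:=\varphi(pNp)\oplus\mathbb C(1-q)$. Put $P_1=N_1\vee L(S)$. By Lemma~\ref{lem:I}(3) and \eqref{eq:good}, $P\prec P_1$, and so $L(C)\prec P_1$. Apply $E_{L(C)}(v_g^*\,\cdot\,)$, for a suitable $g$, to a nonzero element of $I(L(C),P_1)$. As $C$ is normal, we obtain $x\neq0$ and finitely many $x_i$, all in $L(C)$, with $v_cx\in\sum_ix_i(P_1)_1$ for $c\in C$. Hence
\begin{equation}\label{eq:lower}
 \sum_i\|E_{P_1}(x_i^*v_cx)\|_2\geq\|x\|_2^2\qquad(c\in C).
\end{equation}

Let $\psi$ be a conditionally negative definite function on $G$, viewed on $C$. Let $m_t$ be the multiplier of $L(C)$ given by $e^{-t\psi}$, and let $\xi_t$ be the cyclic vector of its bimodule. This vector is $L(S)$-central. Since $pNp$ has property~(T), $\|w\xi_tw^*-\xi_t\|\to0$ as $t\to0$, uniformly over the unitaries $w\in N_1$. The vector of minimal norm in the closed convex hull of the $w\xi_tw^*$ is then $P_1$-central and close to $\xi_t$. So $m_t\to\mathrm{id}$ uniformly on $(P_1)_1$.

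It follows that $\|E_{P_1}(v_c)\|_2\to0$ as $\psi(c)\to\infty$. Approximating $x$ and $x_i$ by finite sums, the left side of \eqref{eq:lower} also tends to $0$. So $\psi$ is bounded. By the Delorme--Guichardet theorem \cite{BHV}, $G$ has property~(T).

\smallskip
\emph{Step 4: the group $\Theta=[C,C]$.}

The group $\Theta$ is normal in $\Lambda$, and its image in $G$ has finite index. The solvable group $C/[\Theta,\Theta]$ is finite modulo the central image of $S$, so $\Theta/[\Theta,\Theta]$ is finite by Schur's theorem. A central extension of a property~(T) group has property~(T) if its abelianization is finite \cite[Theorem~1.7.11]{BHV}. Thus $\Theta$ has property~(T).

Lemma~\ref{lem:I}(5) gives $N\prec L(\Theta)$. It also gives $L(\Theta)\prec N$, because $P$ is generated by increasing algebras $A_j\otimes N\prec^fN$ with $A_j$ finite-dimensional. By Lemma~\ref{lem:comm}, $L(\Theta)\prec^fN$.

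Up to an arbitrarily small uniform error, the unitaries $v_g$ with $g\in\Theta\cap S$ are therefore supported on finitely many cosets of $K$ in $\Gamma$, and also on finitely many cosets of $D$. Since $K\cap D=\{1\}$, this orthonormal set is precompact, hence finite. By Lemma~\ref{lem:vC}, $\Theta\cap\vC(\Theta)$ is then finite. It is normal in $\Lambda$, so it is trivial. In particular, $\Theta\cap S=\{1\}$.

If $cS$ has finite conjugacy class in $G$, then $c\in\vC(\Theta)$. So $[c,C]\subset\Theta\cap\vC(\Theta)=\{1\}$, and $c\in S$. Thus $G$ is ICC. Since $S$ embeds in the abelian group $C/\Theta$, each $\chi\in\widehat S$ extends to a character $\tilde\chi$ of $C$, measurably in $\chi$. Sending $v_c$ to the function $\chi\mapsto\tilde\chi(c)v_{cS}$ identifies
$$
 L(C)=L(S)\ot L(G).
$$

\smallskip
\emph{Step 5: for some isomorphism $\delta:K\to\Theta$, the space}
$$
 \mathcal J_\delta=\{y\in M:\ v_{\delta(k)}y=yu_k\text{ for all }k\in K\}
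$$
\emph{is nonzero.}

Write $B=L(S)$. Since $B\prec A$, there are a homomorphism $\theta:B\to Aq$ and $v\neq0$ with $xv=v\theta(x)$ for $x\in B$. We may take $q$ to be the support of $E_A(v^*v)$, so that $\overline{vA}\cong L^2(Aq)$. Since $A\prec^fB$, the space $L^2(M)$ is spanned by $B$-$A$-bimodules that are finitely generated over $B$. Projecting one of them into $\overline{vA}$, we find $0\neq q_1\leq q$ such that $L^2(Aq_1)$ is finitely generated over $\theta(B)$. The corresponding map of measure spaces is finite-to-one, so $Aq_2=\theta(B)q_2$ for some $0\neq q_2\leq q_1$ in $A$.

Let $w$ be the polar part of $vq_2$. Then $e=w^*w\in A'\cap M=P$, $f=ww^*\in B'\cap M=L(C)$, and $w^*Bw=Ae$. Taking relative commutants gives
$$
 w^*\bigl(B\ot L(G)\bigr)w=e\,(A\ot N)\,e .
$$
Disintegrating over the centers yields isomorphisms between corners of $L(G)$ and corners of $N$. By (H3), $G\cong K$, and $e$ and $f$ have the same trace in almost every pair of corresponding fibers. In particular $G$ is perfect, so $C=S\times\Theta$.

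Cut $w$ down so that this fiberwise trace is $1/r$ on its support, for some integer $r$, and extend $w$ using matrix units in $P$ and $L(C)$. We may then assume $e\in A$ and $f\in B$. Now $\Ad w$ is a measurable field of isomorphisms $N\to L(\Theta)$. By (H3), each is unitarily conjugate to one induced by an isomorphism $K\to\Theta$. There are only countably many of these, so one of them, $\delta$, occurs on a set of positive measure. A measurable choice of the unitaries on that set gives $0\neq y\in\mathcal J_\delta$.

\smallskip
\emph{Step 6: $\mathcal J_\delta$ contains a unitary.}

Let $p_\delta\in N'\cap M=A$ be the join of the right supports of the elements of $\mathcal J_\delta$. It does not change if $\delta$ is replaced by $\Ad g\circ\delta$ with $g\in\Lambda$. Suppose that $y\in\mathcal J_\delta$, $y'\in\mathcal J_{\delta'}$ and $y'y^*\neq0$. For $g$ in the $\Lambda$-Fourier support of $y'y^*$, the set $\{\delta'(k)g\delta(k)^{-1}:k\in K\}$ is finite. So $\delta'=\Ad g\circ\delta$ on a finite index subgroup of $K$, and hence on $K$, because $K$ is ICC.

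Thus any two of the projections $p_\delta$ are equal or orthogonal. Conjugation by $\Gamma$ permutes them, so a nonzero one has finitely many conjugates. Since $\Gamma$ is ICC, $p_\delta=1$.

The space $\mathcal J_\delta$ is a right $A$-module and is closed under taking polar parts. So it contains partial isometries $y_i$ with $\sum_iy_i^*y_i=1$. For $i\neq j$, the element $y_j^*y_i$ lies in the abelian algebra $A$ and has orthogonal left and right supports, so it vanishes. Hence $\sum_iy_i$ is an isometry of the finite factor $M$, that is, a unitary.

\smallskip
\emph{Step 7: conclusion.}

After conjugating $\Lambda$ by this unitary, $K$ is a normal subgroup of $\Lambda$ and $v_k=u_k$ for $k\in K$. Let $g\in\Lambda$. As in Step~6, every $\gamma$ in the $\Gamma$-Fourier support of $v_g$ induces the same automorphism of $K$ as $g$ does. Since $C_\Gamma(K)=D$, we get $v_g\in Au_{\rho(g)}$ for a unique $\rho(g)\in H$. The map $\rho:\Lambda\to H$ is a homomorphism that is the identity on $K$. It is onto because $\Lambda$ generates $M$.

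Let $\Sigma=\ker\rho$, viewed inside $A$. Since $E_A(v_g)=0$ for $g\notin\Sigma$, the group $\Sigma$ is an orthonormal basis of $L^2(A)$. Since $v_g$ and $u_{\rho(g)}$ act in the same way on $A$, it is $Q$-invariant. Finally, $\Sigma\cap K=\{1\}$ gives $\Lambda\cong(\Lambda/K)\times_QH$. Take $E=\Lambda/K$.
\end{proof}

\section{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma=\Gamma_0$. Proposition~\ref{prop:T} gives (1).

Suppose that $L(\Lambda)\cong L(\Gamma)$. By Lemma~\ref{lem:free}, Theorem~\ref{thm:rigidity} applies. Together with Proposition~\ref{prop:laws}, it gives $\Lambda\cong E\times_QH$, where $E$ is an extension of $Q$ by $D_b$ for some $b\in\cB$. The central element $z\in Q$ acts trivially on $H^2(Q,D_b)$, while $z-1$ acts invertibly by \eqref{eq:z}. So $H^2(Q,D_b)=0$, the extension splits, and $\Lambda\cong\Gamma_b$. Conversely, every $\Gamma_b$ has the same factor as $\Gamma$ by Proposition~\ref{prop:iso}. Assertions (2) and (3) now follow from Proposition~\ref{prop:count}, together with Popa's bound when $n=\aleph_0$.

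The same argument applies to $\Gamma^+$, with $H^+$ and $Q^+$ in place of $H$ and $Q$. In that case Proposition~\ref{prop:laws} forces $b=0$, so $\Gamma^+$ is W$^*$-superrigid. Since $[\Gamma^+:\Gamma]=3$, this proves (4) and also realizes the value $\mathbf n=1$.
\end{proof}

\begin{thebibliography}{CIOS26}
\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem[BeOs08]{BeOs} I.~Belegradek and D.~Osin, Rips construction and Kazhdan property (T), \emph{Groups Geom. Dyn.} 2 (2008), 1--12.
\bibitem[BrOz08]{BO} N.~Brown and N.~Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[CFT24]{CFT} I.~Chifan, A.~Fern\'andez Quero and H.~Tan, Rigidity results for group von Neumann algebras with diffuse center, arXiv:2403.01280.
\bibitem[CIOS23]{CIOS} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity, \emph{Ann. of Math.} 198 (2023), 1261--1303.
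\bibitem[CIOS26]{CIOSII} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, Wreath-like products of groups and their von Neumann algebras II: outer automorphisms, \emph{Duke Math. J.} 175 (2026), 287--359.
\bibitem[CY26]{CY} I.~Chifan and Z.~Yang, Bi-exact wreath-like product groups, arXiv:2609.24923.
\bibitem[Con82]{Co82} A.~Connes, Classification des facteurs, \emph{Proc. Sympos. Pure Math.} 38, Part~2 (1982), 43--109.
\bibitem[CJ85]{CJ} A.~Connes and V.~Jones, Property T for von Neumann algebras, \emph{Bull. London Math. Soc.} 17 (1985), 57--62.
\bibitem[DV25]{DV} M.~Donvil and S.~Vaes, W$^*$-superrigidity for groups with infinite center, \emph{Adv. Math.} 480 (2025), 110527.
\bibitem[DHI19]{DHI} D.~Drimbe, D.~Hoff and A.~Ioana, Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups, \emph{J. Reine Angew. Math.} 757 (2019), 197--246.
\bibitem[EJ10]{EJ} M.~Ershov and A.~Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010), 303--347.
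\bibitem[Hig61]{Hi} G.~Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.
\bibitem[IPV13]{IPV} A.~Ioana, S.~Popa and S.~Vaes, A class of superrigid group von Neumann algebras, \emph{Ann. of Math.} 178 (2013), 231--286.
\bibitem[Kan69]{Ka} E.~Kaniuth, Der Typ der regul\"aren Darstellung diskreter Gruppen, \emph{Math. Ann.} 182 (1969), 334--339.
\bibitem[KV17]{KV} A.~Krogager and S.~Vaes, A class of II$_1$ factors with exactly two group measure space decompositions, \emph{J. Math. Pures Appl.} 108 (2017), 88--110.
\bibitem[Lea65]{Le} W.~G.~Leavitt, The module type of homomorphic images, \emph{Duke Math. J.} 32 (1965), 305--311.
\bibitem[Ols93]{Ol} A.~Yu.~Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993), 365--409.
\bibitem[Ope26]{OpenAI} OpenAI, \emph{Ten Advances in Mathematics and Theoretical Computer Science}, Chapter~4, August 2026.
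\bibitem[Pop06]{Po06} S.~Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I, \emph{Invent. Math.} 165 (2006), 369--408.
\bibitem[Pop07]{Po07} S.~Popa, Deformation and rigidity for group actions and von Neumann algebras, \emph{Proc. ICM 2006}, Vol.~I, Eur. Math. Soc., 2007, 445--477.
\bibitem[Vae08]{Va} S.~Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 743--788.
\bibitem[Zho26]{Zhou} S.~Zhou, ICC property (T) groups without W$^*$-superrigidity, arXiv:2608.02327.
\end{thebibliography}

\end{document}
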